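\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\NO}{NO}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Nonorientability bounds that are uniform in the modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every mod-$\nu$ $d$-cycle in $\R^N$ is the reduction of an integral cycle whose mass is larger by a factor of at most $N^{cd^2}$, whatever the value of $\nu$. It follows that integral and real filling volumes are comparable, as are the integral and real flat norms. This answers two questions left open by Robert Young. We also show that the dependence on $N$ cannot be removed, even when $d=\nu=2$.
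\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed curve $T$ in $\R^N$ can be filled by surfaces with integer multiplicities or by surfaces with real multiplicities. Write $\FV(T)$ and $\FV_\R(T)$ for the two least areas. If $U$ fills $\nu T$, then $U/\nu$ is a real filling of $T$, so
\[\FV_\R(T)\le \frac{\FV(\nu T)}{\nu}\le \FV(T).\]
These are equalities when $N\le 3$ \cite{Fed74}. In $\R^4$, however, L.~C.~Young \cite{LCY} found a curve on a Klein bottle with $\FV(2T)<2\FV(T)$, and Morgan \cite{Mor} and White \cite{Whi84} gave examples for other multipliers.

The size of the gap is governed by a lifting problem. If $\partial U=\nu T$, then $U$ is a cycle mod $\nu$, and any integral cycle $R\equiv U\pmod\nu$ gives an integral filling $(U-R)/\nu$ of $T$. Robert Young \cite{RY} therefore defined the \emph{nonorientability} of a mod-$\nu$ cycle $A$ to be
\[\NO(A)=\inf\{\mass R\mid R\text{ is an integral cycle and }R\equiv A \ (\mathrm{mod}\ \nu)\}.\]
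Improving on a bound with a logarithmic loss that comes from work of Guth (see \cite[\S8]{Guth} and \cite[\S4]{RY}), he proved that
\begin{equation}\label{eq:young}
\NO(A)\le C(\nu,d,N)\mass A
\end{equation}
for all mod-$\nu$ $d$-cycles in $\R^N$. His proof decomposes the support of $A$ into uniformly rectifiable sets. Since it measures $A$ by the size of its support, it gives a constant that depends on $\nu$. Two of the questions raised in \cite[\S1]{RY} were left open for this reason.
\begin{enumerate}
\item How does the constant behave as $\nu\to\infty$? In particular, is the ratio $\FV(T)/\FV_\R(T)$ bounded?
\item How does the integral flat norm compare with the real one?
\end{enumerate}
We know of no later progress on either. In this paper, we show that the constant does not depend on $\nu$.

\begin{thm}\label{thm:main}
There is a universal constant $c$ such that if $1\le d<N$, $\nu\ge2$, and $A$ is a $d$-dimensional integral current mod $\nu$ in $\R^N$ with $\partial A=0$, then
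\[\NO(A)\le N^{cd^2}\mass A.\]
\end{thm}

We deduce this from a statement that treats all moduli at once. Let $\T=\R/\Z$, and measure an element of $\T$ by its distance to $0$.

\begin{thm}\label{thm:cell}
There is a universal constant $c$ such that if $1\le d<N$ and $A$ is a cellular $d$-cycle in the unit grid in $\R^N$ with coefficients in $\T$, then there is a real cellular cycle $R\equiv A\pmod 1$ with $\mass R\le N^{cd^2}\mass A$.
\end{thm}

One might hope to remove the dependence on $N$ as well, as one can in the isoperimetric inequality. This is impossible in every dimension $d\ge2$.

\begin{thm}\label{thm:lower}
There is a universal constant $c>0$ such that if $d\ge2$ and $N-d$ is sufficiently large, then $\R^N$ contains a nonzero polyhedral mod-$2$ $d$-cycle $A$ and a nonzero polyhedral integral $(d-1)$-cycle $T$ with
\[\NO(A)\ge c\log\log(N-d)\,\mass A,\qquad \FV(T)\ge c\log\log(N-d)\,\FV(2T).\]
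\end{thm}

In particular, there is no inequality $\FV(T)\le C\FV(2T)$ for polygonal $1$-cycles in Hilbert space. Thus, for fixed $d\ge 2$, the best constant in \eqref{eq:young} is bounded in $\nu$ and unbounded in $N$. We do not determine its rate of growth in $N$, and the gap between our two bounds is large.

\subsection{Applications}

The following corollaries answer the two questions above. In both, $c$ is universal.

\begin{cor}\label{cor:fill}
If $1\le d<N$ and $T$ is an integral $(d-1)$-cycle in $\R^N$, then
\[\FV(T)\le N^{cd^2}\FV_\R(T).\]
Consequently, $\FV(\nu T)\ge \nu N^{-cd^2}\FV(T)$ for all $\nu\geq 1$.
\end{cor}

Let $\cF(T)$ be the infimum of $\mass R+\mass S$ over all decompositions $T=R+\partial S$ with $R$ and $S$ integer rectifiable. Let $\cF_\R(T)$ be the same infimum over real currents of finite mass.

\begin{cor}\label{cor:flat}
If $N\ge 2$, $1\le d\le N$, and $T$ is an integral flat $(d-1)$-chain in $\R^N$, then
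\[\cF_\R(T)\le\cF(T)\le N^{cd^2}\cF_\R(T).\]
\end{cor}

Multiplication by $\nu$ was shown in \cite{RY} to be a topological embedding of the integral flat chains. By Corollary~\ref{cor:flat}, it is bilipschitz, with distortion independent of $\nu$.

\subsection{Techniques}

As in the arguments of Guth and R.~Young, we approximate $A$ in coarser and coarser grids and add up a cost from each scale. Bounding each cost by $\mass A$ loses a logarithm, and \cite{RY} avoids this loss by using uniform rectifiability.

We use a simpler fact. Averaging over translates of a grid is a standard device in deformation theorems \cite{FF,Whi99}, where it costs a constant factor. For cellular chains it costs nothing: passing to a randomly placed coarser grid does not increase the expected mass. The amounts of mass lost at the successive scales therefore sum to at most $\mass A$, and we charge the cost of lifting to these losses. This is in the spirit of the quantitative monotonicity method of Cheeger, Kleiner, and Naor \cite{CKN}. To see losses caused by small coefficients, we replace the mass by a strictly concave version of it. The key estimate, Proposition~\ref{prop:branch}, says that these losses also control how much $A$ branches. The proof is elementary and does not use \eqref{eq:young}.

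For Theorem~\ref{thm:lower}, we map a nonorientable expander surface to a flat torus, a discrete analogue of a Prym variety, and pass to a cover on which the map lifts to a torus in Euclidean space. Two earlier ideas lie behind this construction. Buser and Sarnak \cite{BS} showed that Jacobians of congruence surfaces have no short periods, and Arzhantseva, Guentner, and \v{S}pakula \cite{AGS} used homology covers to embed graphs of large girth coarsely in Hilbert space.

\subsection{Overview}

Section~\ref{sec:prelim} introduces coarsenings. In Section~\ref{sec:apps}, we derive Theorem~\ref{thm:main} and the corollaries from Theorem~\ref{thm:cell}. In Section~\ref{sec:outline}, we reduce Theorem~\ref{thm:cell} to two propositions, which are proved in Sections~\ref{sec:double} and~\ref{sec:two}. Section~\ref{sec:lower} and the appendix prove Theorem~\ref{thm:lower} and are independent of the rest.

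\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and notation}

Until Section~\ref{sec:lower}, we assume that $1\le d<N$, and $f\lesssim g$ means that $f\le N^{cd^2}g$ for some universal constant $c$.

Our conventions for currents are those of \cite{Fed69}; in particular, currents have compact support. The mass of a current mod $\nu$ is its mod-$\nu$ mass. We define $\FV(T)$ using fillings by integral currents and $\FV_\R(T)$ using fillings by normal currents.

A cell of the unit grid has the form $x+[0,1]^J$, where $x\in\Z^N$ and $J\subset\{1,\dots,N\}$. We call $J$ its \emph{type} and orient it by the order of the coordinates. Cellular chains are finite. We write $A(\sigma)$ for the coefficient of $\sigma$ in $A$ and $|A|$ for the mass of $A$, which is the sum of the norms of its coefficients. The norm of $x\in\T$ is $\|x\|=\min\{|y|\mid y\equiv x\}$. We identify a mod-$2$ chain with a set of cells, and then $|A|$ is the number of cells.

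\subsection{Coarsenings}

A \emph{collapse} is a product $q=q_1\times\dots\times q_N$ of surjective maps $q_i\colon\R\to\R$ that send integers to integers and have slope $0$ or $1$ on each interval $[n,n+1]$. It maps cells to cells. A cell \emph{survives} if its image has the same dimension, and otherwise it is \emph{collapsed}. We also write $q$ for the induced chain map.

For an integer $K\ge2$, the \emph{$K$-coarsening} with offset $a\in\{0,\dots,K-1\}^N$ is the collapse $p$ given on $\Z^N$ by
\[p(x)_i=\lfloor (x_i+a_i)/K\rfloor.\]
The sets $p^{-1}(v)\cap\Z^N$, for $v\in\Z^N$, are its \emph{blocks}. A \emph{random} coarsening is one whose offset is uniformly distributed. Whether a cell of type $J$ survives depends only on $a_J=(a_i)_{i\in J}$, and it survives with probability $K^{-|J|}$.

The composition of independent random $K$- and $K'$-coarsenings is a random $KK'$-coarsening. Suppose that $A_0$ is a $d$-chain and that $A_{j+1}=p_jA_j$, where the $p_j$ are independent random $K$-coarsenings. We call $(A_j)$ the \emph{random $K$-sequence} of $A_0$. Almost surely $A_j=0$ for large $j$, since the probability that all the vertices of $A_0$ lie in one block of $p_{j-1}\cdots p_0$ tends to $1$.

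\subsection{Assembling a lift}

The next lemma is a form of the telescoping argument in \cite[\S4]{RY}.

\begin{lemma}\label{lem:tele}
Let $p_0,\dots,p_{m-1}$ be $K$-coarsenings and let $Z_0,\dots,Z_m$ be real $d$-chains with $Z_m=0$. Suppose that all the chains
\[D_j=\partial Z_j,\qquad S_j=Z_{j+1}-p_jZ_j\]
have coefficients in a subgroup $\mathbb K\subset\R$. Then there is a real cycle $R\equiv Z_0\pmod{\mathbb K}$ with
\[|R|\le |Z_0|+\sum_{j<m}K^{(j+1)d}\bigl(|S_j|+N|D_j|\bigr).\]
\end{lemma}

\begin{proof}
For a $K$-coarsening with offset $a$, let $s$ be the chain map induced by $x\mapsto Kx-a$. It multiplies the mass of a $k$-chain by $K^k$.

In one variable, let $h$ send a vertex $x$ to the path from $sp(x)$ to $x$, and send edges to $0$. Then $\mathrm{id}-sp=\partial h+h\partial$. In $N$ variables, the same identity holds for
\[h=\sum_{i=1}^N\pm\,(sp)^{\otimes(i-1)}\otimes h\otimes \mathrm{id}^{\otimes(N-i)},\]
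with the usual signs, and $|hD|\le NK^d|D|$ for every $(d-1)$-chain $D$.

Let $s_j$ and $h_j$ be these operators for $p_j$. Set $V_m=0$ and
\[V_j=s_j(V_{j+1}-S_j)+h_jD_j.\]
Since $\partial S_j=D_{j+1}-p_jD_j$, downward induction gives $\partial V_j=D_j$. Each $V_j$ has coefficients in $\mathbb K$, and $|V_j|\le K^d(|V_{j+1}|+|S_j|+N|D_j|)$. Take $R=Z_0-V_0$.
\end{proof}

\section{Applications}\label{sec:apps}

Here we assume Theorem~\ref{thm:cell}. By scaling, it holds in grids of any side length.

\subsection{Filling volumes and flat norms}

\begin{proof}[Proof of Corollary~\ref{cor:fill}]
Let $U$ be a normal current with $\partial U=T$. By the deformation theorem \cite[4.2.9]{Fed69}, we can write $T=P+\partial S$, where $P$ is an integral cellular cycle in a fine grid and $S$ is an integral current of arbitrarily small mass. Replacing $T$ by $P$ and $U$ by $U-S$, and rescaling, we may assume that $T$ is cellular in the unit grid.

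We make $U$ cellular by using smooth Whitney forms. Let $\eta\colon\R\to[0,1]$ be smooth, with $0\le\eta'\le2$, $\eta=0$ on $(-\infty,0]$, and $\eta=1$ on $[1,\infty)$. In one variable, assign the form $\eta'(x-n)\,dx$ to the edge $[n,n+1]$ and the function $\eta(x-n+1)-\eta(x-n)$ to the vertex $n$. Taking products gives a form $\omega_\sigma$ for each cell $\sigma$. The map $U\mapsto\sum_\sigma U(\omega_\sigma)\sigma$ commutes with $\partial$ and fixes cellular chains. The pointwise norms of the forms of degree $d$ sum to at most $2^d\binom Nd$. We thus obtain a real cellular chain $U'$ with $\partial U'=T$ and $|U'|\lesssim\mass U$.

Since $T$ is integral, $U'$ is a cycle mod $1$. Theorem~\ref{thm:cell} gives a real cycle $R\equiv U'\pmod 1$ with $|R|\lesssim|U'|$, and $U'-R$ is the desired integral filling.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
The first inequality is clear. Integral currents are $\cF$-dense in the integral flat chains, so we may assume that $T$ is an integral current. Suppose that $T=R+\partial S$, where $R$ and $S$ have finite mass and are therefore normal. Let $I=[0,1]$. The integral cycle $Z=\partial(I\times T)$ in $\R\times\R^N$ bounds the real current $I\times R+\partial I\times S$. By Corollary~\ref{cor:fill}, it bounds an integral current $V$ with
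\[\mass V\le (N+1)^{cd^2}(\mass R+2\mass S).\]
Choose $t\in(0,1)$ so that the slice $V_t$ of $V$ by $\{x_0=t\}$ is integral and $\mass V_t\le\mass V$. Let $V_{<t}$ and $Z_{<t}$ be the restrictions to $\{x_0<t\}$, so that $\partial V_{<t}=Z_{<t}+V_t$. The projection $\pi$ to $\R^N$ sends $Z_{<t}$ to $-T$. Hence $T=\pi_\sharp V_t-\partial\pi_\sharp V_{<t}$ and $\cF(T)\le2\mass V$.
\end{proof}

\subsection{Currents modulo $\nu$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $A$ is cellular, then $A/\nu$ is a $\T$-cycle of mass $(\mass A)/\nu$. Let $R$ be the lift given by Theorem~\ref{thm:cell}. Then $\nu R$ is an integral cycle congruent to $A$, and $\mass \nu R\lesssim\mass A$.

In general, the deformation theorem mod $\nu$ \cite[4.2.9, 4.2.26]{Fed69} gives mod-$\nu$ cellular cycles $P_k$ in finer and finer grids that converge to $A$ in the mod-$\nu$ flat norm, lie in a fixed ball, and satisfy $\mass P_k\le 2N^{2d+2}\mass A$. Lift them to integral cycles $R_k$ with $\mass R_k\lesssim\mass A$. After applying the nearest-point projection, we may assume that the $R_k$ lie in the same ball. By the compactness theorem \cite[4.2.17]{Fed69}, a subsequence converges in the flat norm to an integral cycle $R$ with $\mass R\lesssim\mass A$. The mod-$\nu$ flat distance from $R$ to $A$ is zero, so $R\equiv A\pmod\nu$.
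\end{proof}

The cycles in \cite{RY} are allowed to have finite mass and noncompact support. The theorem extends to them. Indeed, by cutting along large spheres with small slices and filling the slices by the isoperimetric inequality, one writes such a cycle as a sum of compactly supported cycles of at most twice the total mass.

\section{Outline of the proof of Theorem~\ref{thm:cell}}\label{sec:outline}

The obvious way to lift a $\T$-cycle is to replace each coefficient by its representative closest to zero. At scales and locations where the cycle neither cancels nor branches, this nearly works. The exception is a sheet whose coefficient is close to $1/2$, where we must choose an orientation. Doubling the cycle removes this difficulty, so we divide the proof into two parts.

\begin{prop}\label{prop:double}
If $A$ is a cellular $d$-cycle with coefficients in $\T$, there is a real cellular cycle $X\equiv 2A\pmod1$ with $|X|\lesssim|A|$.
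\end{prop}

\begin{prop}\label{prop:two}
If $A$ is a cellular $d$-cycle mod $2$, there is an integral cellular cycle $Z\equiv A\pmod 2$ with $|Z|\lesssim|A|$.
\end{prop}

Apart from the explicit constant, Proposition~\ref{prop:two} is the case $\nu=2$ of \cite[Theorem~1.2]{RY}. A reader who only wants a bound independent of $\nu$ can quote that theorem and skip Section~\ref{sec:two}.

\begin{proof}[Proof of Theorem~\ref{thm:cell}]
Let $X$ be as in Proposition~\ref{prop:double}. The $\T$-cycle $A-X/2$ has coefficients in $\{0,1/2\}$, so it equals $Y/2$ for a mod-$2$ cycle $Y$ with $|Y|\le2|A|+|X|$. Lift $Y$ to $Z$ by Proposition~\ref{prop:two}, and let $R=(X+Z)/2$.
\end{proof}

\section{Lifting the double of a cycle}\label{sec:double}

\subsection{Cancellation and branching}

Define $\psi\colon\T\to\R$ by $\psi(x)=x(1-x)$ for $x\in[0,1]$. This function is even, and $\|x\|/2\le\psi(x)\le\|x\|$. For a list $\bx=(x_1,\dots,x_n)$ of elements of $\T$, let
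\[\Psi(\bx)=\sum_i\psi(x_i),\qquad \delta(\bx)=\Psi(\bx)-\psi\Bigl(\sum_i x_i\Bigr).\]
If $x,y\in[0,1]$, then $\delta(x,y)$ equals $2xy$ when $x+y\le1$ and $2(1-x)(1-y)$ otherwise. Hence
\begin{equation}\label{eq:delta}
\delta(x,y)\ge2\|x\|\,\|y\|.
\end{equation}
In particular, $\psi$ is subadditive. If the entries of $\bx$ sum to zero, it follows that $\Psi(\bx)\ge2\psi(x_i)$ for each $i$. For such a list, we define
\[m(\bx)=\max\{\tfrac18,\psi(x_1),\dots,\psi(x_n)\},\qquad b(\bx)=\max\{0,\Psi(\bx)-2m(\bx)\}.\]
If $\bx$ lists the flows into a vertex of a graph, then $b(\bx)$ is a weighted version of the degree minus two. The next lemma describes how it changes when we contract an edge or merge two edges.

\begin{lemma}\label{lem:lists}
Suppose that each list to which $b$ is applied below sums to zero.
\begin{enumerate}
\item If $\bx=(\bx',t)$, $\by=(-t,\by')$, and $\bz=(\bx',\by')$, then $b(\bx)+b(\by)\le b(\bz)$.
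\item $b(x,y,\bz)\le b(x+y,\bz)+17\,\delta(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $b(\bx)+b(\by)>0$. After exchanging $\bx$ and $\by$ if necessary, we have $m(\bx)\ge m(\by)$ and $b(\bx)=\Psi(\bx)-2m(\bx)$. Indeed, if $m(\bx)>m(\by)$, then $m(\bx)$ is attained by an entry of $\bx$, and if the two are equal, we let $\bx$ be a list with $b(\bx)>0$. Since $m(\bz)\le m(\bx)$,
\[b(\bz)\ge\Psi(\bx)+\Psi(\by)-2\psi(t)-2m(\bx)=b(\bx)+\bigl(\Psi(\by)-2\psi(t)\bigr).\]
The last term is nonnegative and at least $\Psi(\by)-2m(\by)$, so it is at least $b(\by)$.

(2) Merging $x$ and $y$ decreases $\Psi$ by $\delta(x,y)$. If it increases $m$, then $\psi(x+y)>1/8$, so $\max\{\|x\|,\|y\|\}>1/16$. By subadditivity and \eqref{eq:delta}, the increase is at most
\[\min\{\psi(x),\psi(y)\}\le16\|x\|\,\|y\|\le8\,\delta(x,y).\qedhere\]
\end{proof}

Let $A$ be a $\T$-cycle of dimension $d$. For each $(d-1)$-cell $e$, let $\bx(e)$ list the coefficients of the $d$-cells containing $e$, multiplied by their incidence signs. This list sums to zero. Define
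\[\Psi(A)=\sum_\sigma\psi(A(\sigma)),\qquad B(A)=\sum_e b(\bx(e)).\]
Then $\Psi(A)\le|A|$ and $B(A)\le2d\,\Psi(A)$.

\begin{prop}\label{prop:branch}
Let $(A_j)$ be the random $2$-sequence of $A$. Then $\mu_j=2^{jd}\,\E\Psi(A_j)$ is nonincreasing, and
\[\sum_{j\ge0}2^{jd}\,\E B(A_j)\le70d\,\Psi(A).\]
\end{prop}

\begin{proof}
We coarsen one coordinate at a time. Let $q_t$ act as a random $2$-coarsening in coordinate $t$ and as the identity in the others. For a cycle $X$, let $\Psi_J(X)$ and $B_I(X)$ be the contributions to $\Psi(X)$ and $B(X)$ from cells of types $J$ and $I$, where $|J|=d$ and $|I|=d-1$.

If the type of a cell contains $t$, the cell survives with probability $1/2$ and is not merged with any other. Thus
\[\Psi_J(X)=2\,\E\Psi_J(q_tX)\quad(t\in J),\qquad B_I(X)=2\,\E B_I(q_tX)\quad(t\in I).\]
If $t\notin J$, the cells of type $J$ merge in pairs, and
\[\lambda_J=\Psi_J(X)-\Psi_J(q_tX)\ge0\]
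is the sum of $\delta$ over the corresponding pairs of coefficients.

If $t\notin I$, each cell $e$ of type $I$ has two preimages $e_0$ and $e_1$, which are joined by a collapsed $d$-cell. To obtain the list of $q_tX$ at $e$, we join the lists of $X$ at $e_0$ and $e_1$ as in Lemma~\ref{lem:lists}(1), then merge pairs of entries as in Lemma~\ref{lem:lists}(2). A cell of type $I\cup\{i\}$ has two faces of type $I$, so
\[B_I(X)\le B_I(q_tX)+34\sum_{i\notin I\cup\{t\}}\lambda_{I\cup\{i\}}\qquad(t\notin I).\]

Now let $X_t=q_t\cdots q_1A$, with independent $q_i$, and let $w_t(J)=2^{|J\cap\{1,\dots,t\}|}$. Set
\[\Psi^t=\E\sum_Jw_t(J)\Psi_J(X_t),\qquad B^t=\E\sum_Iw_t(I)B_I(X_t).\]
Apply the formulas above to $X=X_{t-1}$. They give $\Psi^{t-1}-\Psi^t=\E\sum_{J\not\ni t}w_t(J)\lambda_J\ge0$. Each $J$ contains $d$ types $I$, and $w_t(I)\le w_t(J)$ for each of them, so
\[B^{t-1}-B^t\le34d\,(\Psi^{t-1}-\Psi^t).\]
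Summing over $t$, we find that $\mu_1\le\mu_0$ and
\[B(A)\le2^{d-1}\,\E B(A_1)+34d\,(\mu_0-\mu_1).\]

The same argument applies to each $A_j$. Thus $\mu_{j+1}\le\mu_j$, and $\beta_j=2^{jd}\,\E B(A_j)$ satisfies
\[\beta_j\le\tfrac12\beta_{j+1}+34d\,(\mu_j-\mu_{j+1}).\]
Therefore $\sum_{j<n}\beta_j\le\beta_n+68d\mu_0\le70d\mu_0$ for every $n$.
\end{proof}

\subsection{Rounding}

Choose $\theta$ uniformly from $[1/4,1/2)$. Define $\rho\colon\T\to\R$ by setting, for $x\in[-1/2,1/2]$,
\[\rho(x)=\begin{cases}2x&|x|\le\theta,\\ 2x-\sgn x&|x|>\theta.\end{cases}\]
Since $\rho(\pm1/2)=0$, this is well defined. It is odd, $\rho(x)\equiv2x\pmod1$, and $|\rho(x)|\le2\|x\|$.

\begin{lemma}\label{lem:round}
For every list $\bx$, we have $\E\,|\rho(\sum x_i)-\sum\rho(x_i)|\le32\,\delta(\bx)$. If $\sum x_i=0$, then $\E\,|\sum\rho(x_i)|\le32\,b(\bx)$.
\end{lemma}

\begin{proof}
Since $\delta(x,y,\bz)=\delta(x,y)+\delta(x+y,\bz)$, it suffices to prove the first bound for a pair $(x,y)$ with $\|y\|\le\|x\|$. If $\|x\|\le1/8$, the left side is zero. Suppose that $\|x\|>1/8$. The function $\rho$ has slope $2$, apart from unit jumps at $\pm\theta$, and an arc of length $\|y\|$ contains on average at most $4\|y\|$ of these two points. Applying this to the arcs from $0$ to $y$ and from $x$ to $x+y$, we get
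\[\E\,|\rho(x+y)-\rho(x)-\rho(y)|\le8\|y\|\le64\|x\|\,\|y\|\le32\,\delta(x,y).\]

For the second bound, suppose first that $m(\bx)$ is attained by an entry, say $x_1$. Then $b(\bx)=\delta(x_2,\dots,x_n)$. Since $\rho$ is odd, the claim is the first bound applied to $(x_2,\dots,x_n)$.

Otherwise, every $x_i$ has a representative $\tilde x_i\in(-1/4,1/4)$, and $\sum\rho(x_i)=2\sum\tilde x_i$. The sum $\sum\tilde x_i$ is an integer. If it is nonzero, then $s=\sum\|x_i\|\ge1$, so $b(\bx)\ge s/2-1/4\ge s/4$ and $|\sum\rho(x_i)|\le2s\le8\,b(\bx)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:double}]
Let $(A_j)$ be the random $2$-sequence of $A$, chosen independently of $\theta$. Let $Z_j$ be the real chain obtained by applying $\rho$ to the coefficients of $A_j$. Since $Z_j\equiv2A_j\pmod 1$, the chains $D_j$ and $S_j$ of Lemma~\ref{lem:tele} are integral. By Lemma~\ref{lem:round},
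\[\E|D_j|\le32\,\E B(A_j).\]

For a cell $\sigma'$, let $\bx$ list the coefficients in $A_j$ of the $d$-cells that map onto $\sigma'$. Then $S_j(\sigma')=\rho(\sum x_i)-\sum\rho(x_i)$. The sum of $\delta(\bx)$ over all $\sigma'$ is the contribution of the surviving cells to $\Psi(A_j)$, minus $\Psi(A_{j+1})$. Each cell survives with probability $2^{-d}$, so Lemma~\ref{lem:round} gives
\[2^{(j+1)d}\,\E|S_j|\le32(\mu_j-\mu_{j+1}).\]
By Proposition~\ref{prop:branch},
\[\E\sum_j2^{(j+1)d}\bigl(|S_j|+N|D_j|\bigr)\le32\,(1+70dN2^d)\,|A|.\]
Choose an outcome in which the sequence terminates and the sum is at most its expectation. Since $|Z_0|\le2|A|$, Lemma~\ref{lem:tele} with $\mathbb K=\Z$ completes the proof.
\end{proof}

\section{The mod-2 case}\label{sec:two}

In this section, $A$ is a mod-$2$ cellular $d$-cycle. The \emph{degree} of a $(d-1)$-cell is the number of cells of $A$ containing it. We apply Section~\ref{sec:double} by identifying $\Z_2$ with $\{0,1/2\}\subset\T$. Then $\Psi(A)=|A|/4$, and each cell of degree at least $4$ contributes at least $1/2$ to $B(A)$.

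A \emph{signing} of $A$ is an integral chain with coefficient $\pm1$ on the cells of $A$ and $0$ elsewhere. We will sign the terms of a random sequence from the coarsest to the finest, letting each inherit its signs from the one before wherever possible. This inheritance plays the role that stopping-time regions play in \cite[\S6]{RY}.

\subsection{Monotone cycles}

A \emph{box} is a product of $N$ bounded open intervals with integer endpoints. A cell \emph{lies in} a box $U$ if its relative interior does. Let $\cZ(A,U)$ be the group of integral combinations of the cells of $A$ in $U$ whose boundaries vanish on all the cells in $U$. An element of $\cZ(A,U)$ with all coefficients $\pm1$ is an \emph{orientation of $A$ in $U$}.

Let $|I|=d-1$ and let $y$ be a unit cube of the grid in $\R^I$. The cells of $A$ in $U$ that project onto $y$ can be viewed as the edges of a graph in the grid of $\R^{I^c}$, whose vertices are $(d-1)$-cells of type $I$. We call this graph a \emph{slice}. Its vertices in $U$ have even degree. Its other vertices have degree one, and we call them \emph{exits}.

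We say that $A$ is \emph{monotone in $U$} if every slice is either empty or a single path along which each coordinate is monotone. In that case:
\begin{itemize}
\item $A$ is monotone in every smaller box;
\item if $q$ is a collapse and $U=q^{-1}(U')$, then $qA$ is monotone in $U'$;
\item distinct cells of $A$ in $U$ of the same type $J$ have distinct projections to $\R^J$.
\end{itemize}

\begin{lemma}\label{lem:lift}
Let $q$ be a collapse, let $U'$ be a box, and suppose that $A$ is monotone in $U=q^{-1}(U')$. Then $q\colon\cZ(A,U)\to\cZ(qA,U')$ is a bijection. We have $Z(\sigma)=(qZ)(q\sigma)$ for each surviving cell $\sigma$ of $A$ in $U$, and $Z$ is an orientation if $qZ$ is.
\end{lemma}

\begin{proof}
By induction, we may assume that $q$ collapses a single interval $[n,n+1]$ in a single coordinate, and that both of its endpoints belong to the corresponding side of $U$. The surviving cells of $A$ in $U$ correspond bijectively to the cells of $qA$ in $U'$. So, given $Z'\in\cZ(qA,U')$, the coefficients of a preimage $Z$ on the surviving cells are forced.

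A collapsed $d$-cell in $U$ has the form $\sigma=e\times[n,n+1]$. It is the only collapsed $d$-cell containing $e_0=e\times\{n\}$, so exactly one value of $Z(\sigma)$ makes $\partial Z(e_0)=0$. This defines $Z$ and proves uniqueness. Since $q\partial Z=\partial Z'=0$ in $U'$, the boundary of $Z$ also vanishes on $e_1=e\times\{n+1\}$ and on all other surviving $(d-1)$-cells in $U$. It vanishes on each collapsed cell $g\times[n,n+1]$ because $\partial\partial Z(g\times\{n\})=0$.

If $\sigma\notin A$, then a monotone slice cannot visit both $e_0$ and $e_1$. The vanishing of $\partial Z$ at one that it misses gives $Z(\sigma)=0$. Thus $Z\in\cZ(A,U)$. If $\sigma\in A$, then exactly one other cell of $A$ contains $e_0$. That cell survives, and its coefficient is $\pm Z(\sigma)$. This proves the last claim.
\end{proof}

A monotone cycle need not be orientable, but we now show that most of it is locally orientable. Let $L$ be the least power of $2$ with
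\[L\ge8d^2N4^d\tbinom Nd,\]
and let $K=L^2$. Note that $K^d\lesssim1$. Let $p$ be a $K$-coarsening and write $p=p'p''$, where $p'$ and $p''$ are $L$-coarsenings. We call the blocks of $p''$ \emph{small blocks}. For $v,w\in\Z^N$, let
\[\St v=\prod_i(v_i-1,v_i+1),\qquad U_v=p^{-1}(\St v),\qquad W_w=(p'')^{-1}(\St w).\]
A cell lies in $U_v$ exactly when one of its vertices belongs to the block of $v$, and likewise for $W_w$. A $d$-cell is \emph{inner} if all its vertices belong to one small block. An inner cell lies in only one $W_w$ and only one $U_v$.

Suppose that $A$ is monotone in $U_v$ and that $W_w\subset U_v$. Divide the cells of $A$ in $W_w$ into components, joining two cells when they share a $(d-1)$-face in $W_w$. These faces have degree $0$ or $2$, so each element of $\cZ(A,W_w)$ has constant absolute value on each component. We can therefore fix $O_w\in\cZ(A,W_w)$ with coefficients in $\{0,\pm1\}$ whose support contains that of every element of $\cZ(A,W_w)$. We call a cell of $A$ \emph{regular} if it is inner, it lies in such a $W_w$, and its coefficient in $O_w$ is nonzero.

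\begin{lemma}\label{lem:regular}
If $A$ is monotone in $U_v$, then all but at most $4dL\binom Nd(K+1)^{d-1}$ of the cells of $A$ in $U_v$ are regular.
\end{lemma}

\begin{proof}
Fix a type $J$. The cells of $A$ in $U_v$ of this type project bijectively to a set $\Omega$ of unit cubes in a cube of side $K+1$ in $\R^J$. In each direction, $L+1$ of the $K+1$ unit intervals join different small blocks. So at most $d(L+1)(K+1)^{d-1}$ of these cells fail to be inner.

Since the slices are paths, $\Omega$ meets each axis-parallel row in a set of consecutive cubes. This property is preserved by translations and intersections. Replacing a set with this property by the intersection of its translates by $-L,\dots,L$ in one direction removes at most $2L$ cubes from each row in that direction. Doing this in each direction in turn, we see that all but $2dL(K+1)^{d-1}$ of the cubes $y\in\Omega$ satisfy $y+\{-L,\dots,L\}^J\subset\Omega$.

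It suffices to show that an inner cell $\sigma$ over such a cube $y$ is regular. Suppose that $\sigma$ lies in $W_w$. Let $Q$ be the box that agrees with $W_w$ in the coordinates in $J$ and with $U_v$ in the others. Let $q$ be the identity in the coordinates in $J$ and equal to $p$ in the others. Then $Q=q^{-1}(Q')$ for a box $Q'$. By the choice of $y$, every cell of type $J$ in $Q'$ belongs to $qA$. These cells form a piece of a plane, and their sum is an element of $\cZ(qA,Q')$. Lemma~\ref{lem:lift} lifts it to $Z\in\cZ(A,Q)$ with $Z(\sigma)=1$. Restricting $Z$ to $W_w\subset Q$ shows that $O_w(\sigma)\ne0$.
\end{proof}

\subsection{Passing signs to a finer scale}

Let $n(A,p)$ be the number of cells of $A$ that lie in some $U_v$ in which $A$ is not monotone.

\begin{lemma}\label{lem:step}
For each signing $Z'$ of $pA$, there are a signing $Z$ of $A$ and a number $x\geq 0$ such that
\[|\partial Z|\le4dNx,\qquad|Z'-pZ|\le2x,\qquad x\le\frac{K^d}{8dN}|\partial Z'|+n(A,p).\]
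\end{lemma}

\begin{proof}
Call $v$ and $U_v$ \emph{good} if $A$ is monotone in $U_v$ and $\partial Z'$ vanishes in $\St v$. Otherwise, call them \emph{bad}. When $v$ is good, Lemma~\ref{lem:lift} gives a unique orientation $Y_v$ of $A$ in $U_v$ that maps to the restriction of $Z'$. By the same lemma applied to $U_v\cap U_{v'}$, these orientations agree where they overlap.

Let $Z$ equal $Y_v$ on the cells in each good $U_v$, equal $O_w$ on the regular cells in the bad boxes, and equal $1$ on the remaining cells of $A$. Call a cell of $A$ \emph{exceptional} if it lies in a bad box and is not regular, and let $x$ be the number of exceptional cells.

Let $e$ be a $(d-1)$-cell. If $e$ lies in a good box, then $\partial Z(e)=0$. Otherwise, $e$ lies in a bad box, and so does every cell containing it. If none of the cells of $A$ containing $e$ is exceptional, then they are all regular and lie in the same $W_w$, so again $\partial Z(e)=0$. A $d$-cell has $2d$ faces and $|\partial Z(e)|\le2N$, which gives the first bound.

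If a $d$-cell $\sigma'$ has a good vertex, then $Z'$ and $pZ$ agree on $\sigma'$. If not, the cells of $A$ that map onto $\sigma'$ lie in bad boxes and are not inner, so they are exceptional. Their number bounds both $|pZ(\sigma')|$ and $|Z'(\sigma')|$, which gives the second bound.

Finally, there are at most $2^{d-1}|\partial Z'|$ bad boxes in which $A$ is monotone. By Lemma~\ref{lem:regular} and the choice of $L$, together they contain at most
\[2^{d-1}|\partial Z'|\cdot4dL\tbinom Nd(2K)^{d-1}=\frac{4^dd\binom Nd}{L}K^d|\partial Z'|\le\frac{K^d}{8dN}|\partial Z'|\]
exceptional cells. The other exceptional cells are counted by $n(A,p)$.
\end{proof}

\begin{lemma}\label{lem:rare}
If $p$ is a random $K$-coarsening, then
\[\E\,n(A,p)\lesssim\bigl(|A|-K^d\,\E|pA|\bigr)+K^d\,\E B(pA).\]
\end{lemma}

\begin{proof}
Put two cells of the grid in the same \emph{class} if they have the same type $J$, the same projection to $\R^J$, and the same image under the $J^c$-coordinates of $p$. The classes of type $J$ depend only on $a_{J^c}$, while their survival depends only on $a_J$. Each surviving class is the full preimage of one cell of that type.

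It follows that $K^d\,\E|pA|$ is the expected number of classes containing an odd number of cells of $A$. Call a cell of $A$ \emph{crowded} if its class contains another cell of $A$, and let $\kappa$ be the number of crowded cells. Since $k-(k\bmod2)\ge2k/3$ for $k\ge2$,
\[\E\kappa\le\tfrac32\bigl(|A|-K^d\,\E|pA|\bigr).\]

A class of $(d-1)$-cells of type $I$ is a cubical block of vertices in the grid of $\R^{I^c}$. Call it \emph{branched} if at least four of its sides are each crossed by an odd number of cells of $A$. This condition depends only on $a_{I^c}$, and a branched class that survives gives a cell of degree at least $4$ in $pA$. So the number $\beta$ of branched classes satisfies
\[\E\beta\le2K^{d-1}\,\E B(pA).\]

Suppose that $U_v$ contains no crowded cell and no branched class. Then no slice in $U_v$ has two parallel edges that span the same coordinate interval. So a slice has no loops, and it has at most one exit on each side of the box. Its number of exits is even and less than four. It is therefore empty or a single path, and this path is monotone. Thus $A$ is monotone in $U_v$.

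Each cell and each class lies in at most $2^d$ of the $U_v$, and each $U_v$ contains at most $\binom Nd(K+1)^d$ cells of $A$ that are not crowded. Hence
\[n(A,p)\le\kappa+2^d\tbinom Nd(K+1)^d(\kappa+\beta).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Let $(A_j)$ be the random $K$-sequence of $A$ and let $n_j=n(A_j,p_j)$. Since $K$ is a power of $2$, this sequence is distributed as a subsequence of the random $2$-sequence. By Lemma~\ref{lem:rare} and Proposition~\ref{prop:branch},
\[\E\sum_jK^{jd}n_j\lesssim|A|+\sum_{j\ge1}K^{jd}\,\E B(A_j)\lesssim|A|.\]
Fix an outcome in which $\sum_j K^{jd}n_j\lesssim|A|$ and $A_m=0$ for some $m$.

Starting from $Z_m=0$ and $x_m=0$, use Lemma~\ref{lem:step} to construct signings $Z_j$ of $A_j$ and numbers $x_j$ for $j=m-1,\dots,0$. Then $x_j\le\frac12K^dx_{j+1}+n_j$, so
\[\sum_jK^{jd}x_j\le2\sum_jK^{jd}n_j\lesssim|A|.\]
The chains $D_j$ and $S_j$ of Lemma~\ref{lem:tele} have even coefficients and mass $\lesssim x_j$. That lemma, with $\mathbb K=2\Z$, gives the desired cycle.
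\end{proof}

\section{Dependence on the ambient dimension}\label{sec:lower}

In this section, we prove Theorem~\ref{thm:lower}. From now on, $c$ and $C$ denote positive universal constants, which may change from line to line. We write $|\cdot|$ and $\|\cdot\|$ for the $\ell^1$ and $\ell^2$ norms of simplicial chains and of functions on finite sets.

Given a closed triangulated surface $M$, let $G$ be the $3$-regular graph whose vertices are the oriented triangles of $M$, with $t$ joined to $t'$ when they share an edge and are oriented coherently across it. This is the dual graph of the orientation cover. A $2$-chain on $M$ is a function $g$ on $G$ that is \emph{odd}, meaning that $g(-t)=-g(t)$. If $\alpha$ is a real function on the directed edges of $G$ with $\alpha(t',t)=-\alpha(t,t')$, let
\[\cE_\alpha(g)=\sum_{t\sim t'}\bigl|g(t)-e^{2\pi i\alpha(t,t')}g(t')\bigr|^2,\]
where the sum is over the edges of $G$.

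\begin{lemma}\label{lem:surfaces}
For every sufficiently large $N$, there are a number $\ell\ge c\log N$ and a closed connected triangulated surface $M$ with at most $N/2$ edges such that:
\begin{enumerate}
\item every closed edge path of length at most $\ell$ is null-homotopic;
\item $M$ has a simplicial automorphism $\iota$ with $\iota^3=1$ that moves every vertex a distance greater than $\ell$ in the $1$-skeleton;
\item every $g\colon G\to\mathbb C$ with mean $m$ satisfies $\|g-m\|^2\le C\,\cE_0(g)$.
\end{enumerate}
\end{lemma}

Condition (3) implies that $M$ is nonorientable. The lemma follows from standard results on congruence covers, and we prove it in the appendix.

\subsection{A surface in Euclidean space}

Let $H=C_1(M;\R)$ and let $P$ be the orthogonal projection of $H$ onto the orthogonal complement of $\partial C_2(M;\R)$. Define $\Phi=P(1-\iota)$. Then $\Phi$ vanishes on boundaries, $\|\Phi\|\le2$, and
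\begin{equation}\label{eq:prym}
\Phi(1+\iota+\iota^2)=0.
\end{equation}

Let $\Lambda\subset H$ be the image under $\Phi$ of the integral $1$-cycles. It is a finitely generated group of rational vectors, so by the Gram--Schmidt process it has a finite-index subgroup $\Lambda'$ with an orthogonal basis. The flat manifold $H/\Lambda'$ is a product of circles and lines. Using round circles, we obtain a $1$-Lipschitz map $j\colon H/\Lambda'\to\R^N$ that shrinks distances by a factor of at most $2$.

Let $\widetilde M$ be the finite connected cover of $M$ corresponding to the kernel of the map $\pi_1(M)\to\Lambda/\Lambda'$ induced by $\Phi$. For a vertex $\tilde x$ of $\widetilde M$, let $F(\tilde x)=\Phi\gamma\in H/\Lambda'$, where $\gamma$ is the projection to $M$ of an edge path from a base vertex to $\tilde x$. The map $F$ is equivariant under the deck group $\Lambda/\Lambda'$. Let $f\colon\widetilde M\to\R^N$ be linear on each simplex and equal to $j\circ F$ on the vertices. The images of the edges have length at most $2$, so the images of the triangles have area at most $2$.

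\begin{lemma}\label{lem:compress}
If $\tilde x$ and $\tilde y$ are vertices of $\widetilde M$ with $|f(\tilde x)-f(\tilde y)|\le r\le c\sqrt\ell$, then they are joined by an edge path of length at most $Cr^2$.
\end{lemma}

\begin{proof}
We first claim that each integral $1$-chain $\gamma$ on $M$ differs by a real boundary from an integral chain $\beta$ with $|\beta|\le C\|P\gamma\|^2$.

Write $P\gamma=\gamma-\partial u$, and let $z=e^{2\pi iu}\colon G\to\mathbb C$. Since $\partial u\equiv-P\gamma\pmod1$, we have $\cE_0(z)\le C\|P\gamma\|^2$. The mean $m$ of $z$ is real because $u$ is odd. Let $\zeta\in\{\pm1\}$ be closest to $m$. No point of the unit circle is closer to $m$, so by (3),
\[\|z-\zeta\|\le2\|z-m\|\le C\|P\gamma\|.\]
Hence there is a real $2$-chain $u_0$ with $\|u_0\|\le C\|P\gamma\|$ such that the coefficients of $u-u_0$ are either all in $\Z$ or all in $\frac12+\Z$. In both cases $\partial(u-u_0)$ is integral. So
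\[\beta=\gamma-\partial(u-u_0)=P\gamma+\partial u_0\]
is integral, and $|\beta|\le\|\beta\|^2\le C\|P\gamma\|^2$. This proves the claim.

Let $x,y\in M$ be the projections of $\tilde x$ and $\tilde y$. Project a path from $\tilde x$ to $\tilde y$ and add a suitable integral cycle whose image under $\Phi$ lies in $\Lambda'$. This gives an integral chain $\gamma$ with $\partial\gamma=y-x$ such that $\Phi\gamma$ represents $F(\tilde y)-F(\tilde x)$ and $\|\Phi\gamma\|\le2r$. The claim, applied to $(1-\iota)\gamma$, gives an integral chain $\beta$ with
\[P\beta=\Phi\gamma,\qquad \partial\beta=y-x-\iota y+\iota x,\qquad|\beta|\le Cr^2\le\ell/3.\]

Consider the component of $x$ in the union of $\{x\}$ and the support of $\beta$. The coefficients of $\partial\beta$ on this component sum to zero. By (2), it does not contain $\iota x$, so it contains $y$. Thus there is a path $\gamma'$ from $x$ to $y$ of length at most $|\beta|$. The cycle $\beta-(1-\iota)\gamma'$ has length at most $\ell$, so it is a boundary by (1). Therefore $\Phi\gamma'=P\beta=\Phi\gamma$, and the lift of $\gamma'$ that starts at $\tilde x$ ends at $\tilde y$.
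\end{proof}

The next lemma says that $\widetilde M$ is far from orientable. It is the reason for the factor $1-\iota$ in the definition of $\Phi$.

\begin{lemma}\label{lem:gap}
Every complex $2$-chain $s$ on $\widetilde M$ satisfies $\|s\|^2\le C\|\partial s\|^2$.
\end{lemma}

\begin{proof}
The deck group is abelian and commutes with $\partial$, so by orthogonality we may assume that $s\ne0$ transforms by a character. Write this character as $\lambda\mapsto e^{2\pi i\langle\xi,\lambda\rangle}$, where $\xi\in H$ and $\langle\xi,\Lambda'\rangle\subset\Z$.

Since $\Phi$ vanishes on the boundary of each triangle, we can extend $F$ affinely over the triangles, with each edge $e$ moving by $\Phi e$. Let $F(\tilde t)$ be the value at the barycenter of $\tilde t$. Then
\[s(\tilde t)=g(t)\,e^{2\pi i\langle\xi,F(\tilde t)\rangle}\]
for an odd function $g$ on $G$, and $\|\partial s\|^2/\|s\|^2=\cE_\alpha(g)/\|g\|^2$. Here, for adjacent triangles $t$ and $t'$ with vertices $x,y,z$ and $x,y,z'$,
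\[\alpha(t,t')=\tfrac13\bigl\langle\xi,\Phi([z,x]+[x,z'])\bigr\rangle.\]
By \eqref{eq:prym}, the sum of $\alpha$ over each orbit of $\iota$ is zero.

Normalize $g$ so that $\|g\|=\|1\|$, and write $g=|g|u$, where $|g|$ is the pointwise modulus and $u$ is odd and unimodular. We have $\cE_0(|g|)\le\cE_\alpha(g)$. By (3), the mean $m$ of $|g|$ satisfies $\||g|-m\|^2\le C\cE_\alpha(g)$, and by the normalization, $\|m-1\|\le\||g|-m\|$. Thus
\[\|g-u\|^2=\||g|-1\|^2\le C\cE_\alpha(g),\]
and so $\cE_\alpha(u)\le C\cE_\alpha(g)$.

Now let $h(t)=u(t)u(\iota t)u(\iota^2t)$. The three twists cancel, so $\cE_0(h)\le9\,\cE_\alpha(u)$. The function $h$ is odd, so its mean is zero. By (3),
\[\|g\|^2=\|h\|^2\le C\cE_0(h)\le C\cE_\alpha(g).\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Suppose first that $d=2$. Let $n$ be the number of triangles of $\widetilde M$, and let $Y_0$ be their sum, with arbitrary orientations. Write $\partial Y_0=2T_0$, and let $Y=f_\sharp Y_0$ and $T=f_\sharp T_0$. Then $\partial Y=2T$ and $\mass Y\le2n$. We will show that $\FV(T)\ge cn\log\ell$.

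\emph{Every integral cycle $T_1$ homologous to $T_0$ in $\widetilde M$ has $|T_1|\ge cn$.} Indeed, if $T_0-T_1=\partial S$, then $Y_1=Y_0-2S$ has odd coefficients and boundary $2T_1$. Let $s_1$ be the chain whose coefficients are the signs of those of $Y_1$. Then $\partial s_1$ has coefficients in $\{0,\pm2\}$ and vanishes wherever $T_1$ does. By Lemma~\ref{lem:gap}, $n\le C\|\partial s_1\|^2\le C|T_1|$.

Next, let $\Delta(z)$ be the distance from $z\in\R^N$ to the image of the vertex set of $\widetilde M$. Let $2\le r\le c\sqrt\ell$, where $c$ is small, and let $O=\{\Delta<2r\}$. For each $z\in O$, choose a vertex $\pi(z)$ whose image is closest to $z$. By Lemma~\ref{lem:compress}, $f$ is injective on the vertices, so $\pi\circ f$ fixes them.

We compute $H_1(O;\Z)$ using singular simplices of diameter at most $r$. Send such a $1$-simplex, with endpoints $z$ and $z'$, to a shortest edge path from $\pi(z)$ to $\pi(z')$. By Lemma~\ref{lem:compress}, this path has length at most $Cr^2\le\ell/3$. The boundary of a $2$-simplex therefore goes to a null-homotopic loop, and we obtain a homomorphism
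\[\pi_*\colon H_1(O;\Z)\to H_1(\widetilde M;\Z),\qquad \pi_*[T]=[T_0].\]

Let $V$ be an integral current with $\partial V=T$. Since $\Delta\le1$ on $T$, for almost every $r$ the slice of $V$ by $\{\Delta=r\}$ is, up to sign, an integral cycle homologous to $T$ in $O$. Its mass $\lambda(r)$ satisfies $\int\lambda\le\mass V$. By \cite[4.2.25]{Fed69}, the slice is a sum of closed Lipschitz curves of total length $\lambda(r)$. The curves of length at most $r$ bound cones in $\{\Delta\le3r/2\}$ of finite total mass, so we may discard them. The homology of integral currents in $O$ agrees with singular homology \cite{FF}, so the remaining curves represent $[T]$. They can be cut into at most $2\lambda(r)/r$ arcs of length at most $r$. Applying $\pi_*$, we represent $[T_0]$ by a cycle of length at most $Cr\lambda(r)$. Hence $\lambda(r)\ge cn/r$, and
\[\mass V\ge\int_2^{c\sqrt\ell}\frac{cn}{r}\,dr\ge cn\log\ell.\]

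We have found polyhedral chains with $\partial Y=2T\ne0$ and
\begin{equation}\label{eq:ratio}
\FV(T)\ge c\log\log N\,\mass Y.
\end{equation}

To raise both $d$ and $N$ by one, choose polyhedral chains $V$ and $W$ with $\partial V=T$ and $\partial W=2V-Y$. For $I=[0,h]$, let
\[T'=\partial(I\times V),\qquad Y'=I\times Y+\partial I\times W.\]
Then $\partial Y'=2T'$ and $\mass Y'\le h\mass Y+2\mass W$. Almost every slice over $I$ of a filling of $T'$ is a filling of $\pm T$, so $\FV(T')\ge h\FV(T)$. As $h\to\infty$, we lose arbitrarily little in the ratio $\FV(T)/\mass Y$. Thus \eqref{eq:ratio} holds for all $d\ge2$, with $N-d$ in place of $N$.

Finally, $\FV(2T)\le\mass Y$. If $A=Y\bmod2$ and $R$ is an integral cycle congruent to $A$, then $(Y-R)/2$ fills $T$, so $\NO(A)\ge2\FV(T)-\mass Y$. Since $\mass A\le\mass Y$, both claims follow. \qed

\appendix

\section{Proof of Lemma~\ref{lem:surfaces}}

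The form $Q=x^2+y^2-3z^2$ has no nontrivial rational zero, so $\Gamma_0=\mathrm{SO}(Q,\Z)$ acts faithfully, discretely, and cocompactly on the hyperbolic plane $\mathbb H^2=\{Q<0\}/\R^*$. The element $\operatorname{diag}(1,-1,-1)$ reverses orientation. For a finite-index subgroup $\Gamma\subset\Gamma_0$, let $\Gamma^+$ be its orientation-preserving subgroup, and let $\Gamma(p)$ be the kernel of reduction mod $p$.

By strong approximation \cite{Nori}, for all large primes $p$ the reduction of $\Gamma$ contains the kernel $\Omega_p\cong\mathrm{PSL}_2(\F_p)$ of the spinor norm on $\mathrm{SO}(Q,\F_p)$. By quadratic reciprocity, there is an $m$ such that the spinor norms of a finite generating set of $\Gamma_0$ are squares mod $p$ for all large $p\equiv1\pmod m$. For such $p$, both $\Gamma$ and $\Gamma^+$ reduce onto exactly $\Omega_p$. So if $\Gamma$ contains an orientation-reversing element, then $\Gamma(p)$ does too.

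Fix one such prime $p_0$ for $\Gamma_0$, and let $\Gamma=\Gamma_0(p_0)$. This group is torsion-free and contains orientation-reversing elements. Triangulate the closed surface $\Gamma\backslash\mathbb H^2$. Given a large $N$, use the prime number theorem for arithmetic progressions to choose a prime $p\equiv1\pmod m$ with $N^{1/4}\le p\le2N^{1/4}$. Let
\[M=\Gamma(p)\backslash\mathbb H^2,\]
with the lifted triangulation. This is a normal cover with group $\Omega_p$, so it has at most $Cp^3\le N/2$ edges.

A nontrivial element of $\Gamma(p)$ has an entry of size at least $p-1$, so its word length in $\Gamma$ is at least $c\log p$. Since the cover is normal, we can choose $\ell\ge c\log p$ so that every closed edge path in $M$ of length at most $3\ell$ is null-homotopic. This proves (1).

Let $\iota\in\Omega_p$ be a deck transformation of order $3$. Suppose that a path of length at most $\ell$ joins $x$ to $\iota x$. This path and its two translates form a null-homotopic loop. So the path projects to a nontrivial element of $\Gamma$ whose cube is trivial, which is impossible. This proves (2).

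The orientation cover of $M$ is $\Gamma^+(p)\backslash\mathbb H^2$. Thus $G$ is a normal cover of a fixed finite graph, the dual graph of $\Gamma^+\backslash\mathbb H^2$. Contracting the lifts of a spanning tree turns $G$ into the Cayley graph of the reduction of $\Gamma^+$ mod $p$, with respect to a fixed generating set of $\Gamma^+$. Salehi Golsefidy and Varj\'u \cite[Theorem~1]{SGV} proved that the mod-$p$ Cayley graphs of a finitely generated subgroup of $\mathrm{GL}_n(\Z)$ form a family of expanders if the identity component of its Zariski closure is perfect. Here the Zariski closure is $\mathrm{SO}(Q)$, which is connected and perfect. So the graphs $G$ form a family of expanders, and (3) follows from the discrete Cheeger inequality. \qed

\begin{thebibliography}{AG\v{S}12}

\bibitem[AG\v{S}12]{AGS} G. Arzhantseva, E. Guentner, and J. \v{S}pakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. \textbf{22} (2012), 22--36.

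\bibitem[BS94]{BS} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.

\bibitem[CKN11]{CKN} J. Cheeger, B. Kleiner, and A. Naor, \emph{Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$}, Acta Math. \textbf{207} (2011), 291--373.

\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Fed74]{Fed74} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. \textbf{24} (1974/75), 351--407.

\bibitem[FF60]{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. \textbf{72} (1960), 458--520.

\bibitem[Gut13]{Guth} L. Guth, \emph{Contraction of areas vs.\ topology of mappings}, Geom. Funct. Anal. \textbf{23} (2013), 1804--1902.

\bibitem[Mor84]{Mor} F. Morgan, \emph{Area-minimizing currents bounded by higher multiples of curves}, Rend. Circ. Mat. Palermo \textbf{33} (1984), 37--46.

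\bibitem[Nor87]{Nori} M. V. Nori, \emph{On subgroups of $\mathrm{GL}_n(\F_p)$}, Invent. Math. \textbf{88} (1987), 257--275.

\bibitem[SGV12]{SGV} A. Salehi Golsefidy and P. P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. \textbf{22} (2012), 1832--1891.

\bibitem[Whi84]{Whi84} B. White, \emph{The least area bounded by multiples of a curve}, Proc. Amer. Math. Soc. \textbf{90} (1984), 230--232.

\bibitem[Whi99]{Whi99} B. White, \emph{The deformation theorem for flat chains}, Acta Math. \textbf{183} (1999), 255--271.

\bibitem[You63]{LCY} L. C. Young, \emph{Some extremal questions for simplicial complexes. V. The relative area of a Klein bottle}, Rend. Circ. Mat. Palermo \textbf{12} (1963), 257--274.

\bibitem[You18]{RY} R. Young, \emph{Quantitative nonorientability of embedded cycles}, Duke Math. J. \textbf{167} (2018), 41--108. Section and theorem numbers refer to arXiv:1312.0966.

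\end{thebibliography}

\end{document}
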